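\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mbR}{\mathbb R}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcD}{\mathcal D}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ri}{{\rm i}}
\newcommand{\re}{{\rm e}}
\newcommand{\rd}{{\rm d}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\talpha}{\widetilde\alpha}
\def\d{{\partial}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Modified Scattering for the ILW Equation}
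\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the long-time behaviour of the radiation for the intermediate long wave (ILW) equation on the line. Every real solution with $\langle x\rangle^{1/2+\eps}u_0\in L^2$, of any size, approaches in $L^2(-\infty,0)$ a linear wave with a logarithmic phase correction, whose amplitude and phase we compute. The convergence holds on the whole line exactly when the difference-differential Lax operator has no negative eigenvalues.
\end{abstract}

\section{Introduction}

Long internal waves in a stratified fluid of finite depth are modelled by the intermediate long wave (ILW) equation~\cite{Jos77}. After a rescaling that fixes the depth, it reads
\begin{gather}\label{eq:ILW}
u_t=\ri\Omega(D)u-\big(u^2\big)_x,\qquad \Omega(p):=p^2\coth\frac p2-2p,\qquad D:=-\ri\d_x,
\end{gather}
where $u=u(t,x)$ is real. Its solitons travel to the right, and its linear waves travel to the left.

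The radiation is understood for both limits of this equation. For the Korteweg--de Vries equation it is given by the Zakharov--Manakov formula \cite{ZM76}, see \cite{GT09} for a proof. For the Benjamin--Ono equation it was recently shown in \cite{GGM26} to be asymptotically free. For the ILW equation an inverse scattering scheme was proposed in \cite{KAS82}, but, to our knowledge, the behaviour of the radiation has remained an open problem (see the survey \cite{Sau18}), even for small Schwartz data. Ifrim and Saut \cite{IS23} proved dispersive bounds for localized data of size $\epsilon\ll1$ up to times of order $\epsilon^{-2}$. For large data there are local decay results \cite{LP24,MPS19}. The direct scattering problem was made rigorous by Perry and Wu \cite{PW26}, and a Jost--Pais theorem was obtained by Killip, Vi\c{s}an and Wu \cite{KVW26}. The main obstacle on the inverse side is that the Riemann--Hilbert problem is nonlocal.

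In this paper we solve the problem for all real data with $\langle x\rangle^{1/2+\eps}u_0\in L^2$, without smallness, smoothness or genericity assumptions. We find an explicit function $u_+\in L^2$ such that
\begin{gather*}
u(t)-\exp\left(\ri t\Omega(D)+\ri\sgn(D)\frac{|\widehat u_+(D)|^2}{\pi\Omega'(D)}\log t\right)u_+\longrightarrow0\qquad\text{in $L^2(-\infty,0)$ as $t\to+\infty$},
\end{gather*}
and we compute the mass that remains on the other half-line, see Theorem~\ref{main theorem}. The statement is in $L^2$ and has no rate, so it does not include the pointwise bounds conjectured in \cite{IS23}.

Our starting point is the idea of Buryak and Rossi \cite{BR18}, who described the ILW hierarchy by writing the Lax operator $\re^{\ri\eps\d_x}+u-\tau\ri\eps\d_x$ in the form $L-\tau\log L$. We use this formal relation analytically. The eigenvalue $z$ of $L$ serves as the spectral parameter, and the other branches of the logarithm provide the resolvents from which the Jost solutions are built. Near the continuous spectrum exactly two values of $z$ interact, so that locally the problem is a $2\times2$ one. We never solve the nonlocal Riemann--Hilbert problem. The global information comes from a positive trace formula in the $z$-plane, applied to the parts of the solution on the two sides of a point.

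For the local analysis we use the parabolic cylinder model of Its and Deift--Zhou \cite{DZ93,Its81} and the $\bar\d$-method of \cite{DM08}. Testing a solution at the scale $\sqrt t$ follows \cite{IT15}, and improving a weak limit to a strong one by a Plancherel identity follows \cite{GGM26}. The results of Section~\ref{subsection:Jost} overlap with \cite{KVW26,PW26}. We prove them in the form and for the class of potentials that we need.

\section{ILW equation}

We write $\widehat u(p):=\int\re^{-\ri px}u\,\rd x$, $\langle x\rangle:=\big(1+x^2\big)^{1/2}$, $\mbR_+:=[0,\infty)$ and $X:=L^1\cap L^2$. The $L^2$ norm is denoted by $\|\cdot\|$. All potentials are real. We have $|\Omega(p)|\le C|p|^3$ and $\Omega''(p)>0$ for $p>0$, and $\Omega'$ maps $(0,\infty)$ onto itself.

Equation~\eqref{eq:ILW} has global $H^\infty$ solutions for $H^\infty$ data \cite{ABFS89}. The solution map extends to a continuous map $L^2\to C\big([-T,T];L^2\big)$ for every $T$, and $\|u(t)\|$ is conserved \cite{IS23}. Since $\Omega$ is smooth with polynomially bounded derivatives, the usual energy estimates for $x^k\d_x^ju$ show that Schwartz data give Schwartz solutions (cf.~\cite{LP24}). These also conserve $\int u\,\rd x$.

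The Lax operator is
\begin{gather*}
\mcL_u:=D+\Lambda-1-u=a(D)-u,\qquad \Lambda:=\re^{\ri\d_x},\qquad a(\zeta):=\zeta+\re^{-\zeta}-1.
\end{gather*}
It is the operator of \cite{BR18} with $\eps=\tau=1$ and with $u$ replaced by $-1-u$, see also \cite{GK80,HKV25}. Let $R(\lambda):=(\mcL_u-\lambda)^{-1}$, let $R^0$ be the resolvent for $u=0$, and let $\mcD\subset H^1$ be the domain of $a(D)$.

The preimages under $a$ of unit intervals have bounded measure. Hence $\|R^0(\lambda)\|_{L^2\to L^\infty}\le C\dist(\lambda,\mbR_+)^{-1/2}$ when this distance is at least $1$. So, for $u\in L^2$, the operator $uR^0$ is Hilbert--Schmidt, and $\mcL_u$ is self-adjoint on $\mcD$, is bounded below in terms of $\|u\|$ and has essential spectrum $\mbR_+$. The Neumann series far from $\mbR_+$ and the first resolvent identity give
\begin{gather}\label{eq:resolvent bound}
\|R(\lambda)\|_{L^2\to L^\infty}\le C\big(1+\dist(\lambda,\spec\mcL_u)^{-1}\big),
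\end{gather}
where $C$ depends only on an upper bound for $\|u\|$.

The regularized determinant (see \cite[Chapter~9]{Sim05})
\begin{gather*}
d(\lambda):={\det}_2\big(1-uR^0(\lambda)\big),\qquad\lambda\in\mbC\setminus\mbR_+,
\end{gather*}
is holomorphic, and its zeros are the negative eigenvalues, with multiplicity. It is conserved by smooth solutions of~\eqref{eq:ILW}. Indeed, this is proved for large negative $\lambda$ in \cite[Proposition~4.1]{HKV25}, and it extends by analyticity. For non-real $\lambda$ we have $\log d=-\int_0^1\theta\tr\big(uR^0u(\mcL_{\theta u}-\lambda)^{-1}\big)\rd\theta$. Therefore, with constants of the same kind,
\begin{gather}\label{eq:log d}
|\log d(\lambda)|\le C\big(1+|\Im\lambda|^{-2}\big),\qquad \log d(\lambda)=O\big(\dist(\lambda,\mbR_+)^{-1}\big)\quad\text{far from $\mbR_+$}.
\end{gather}

\section{Scattering data of the Lax operator}

The spectral parameter is introduced in Section~\ref{subsection:parameter} and the reflection coefficient in Section~\ref{subsection:Jost}. Section~\ref{subsection:trace} contains the trace formula.

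\subsection{Spectral parameter}\label{subsection:parameter}

On the level of symbols, the relation of \cite{BR18} is
\begin{gather*}
\lambda=a(\zeta)=z-\log z-1,\qquad z=\re^{-\zeta}.
\end{gather*}
It is classical that $a$ maps the strip $0<\Im\zeta<2\pi$ conformally onto $\mbC\setminus(\mbR_+\cup(2\pi\ri+\mbR_+))$. Since $a(\zeta+2\pi\ri)=a(\zeta)+2\pi\ri$, every $\lambda\ne0$ with $|\Im\lambda|<2\pi$ has exactly two preimages in the strip $|\Im\zeta|<2\pi$. They are either both real or on opposite sides of the real axis. For real $\lambda$ we call them $\zeta_\pm$, and the numbers $z_\pm:=\re^{-\zeta_\pm}$ are
\begin{gather*}
z_+=\frac p{\re^p-1},\qquad z_-=\frac p{1-\re^{-p}},\qquad p:=\zeta_+-\zeta_-=z_--z_+\in(0,\infty),\qquad\text{if $\lambda>0$},\\
z_\pm=\kappa\cot\kappa\mp\ri\kappa,\qquad \kappa:=\Im\zeta_+\in(0,\pi),\qquad\text{if $\lambda<0$}.
\end{gather*}
We put $z_\pm(0):=1$ and continue $\zeta_\pm$ analytically near $(0,\infty)$. For $\lambda>0$ one checks that
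\begin{gather}\label{eq:identities}
(1-z_-)^2-(1-z_+)^2=\Omega(p),\qquad \beta^2:=(1-z_+)(z_--1)=\frac{\Omega'(p)}2,\qquad\frac{\rd p}{\rd\lambda}=\frac p{\beta^2}.
\end{gather}
We take $\beta>0$, and we regard functions of $\lambda>0$ also as functions of $p$.

The monodromy of the logarithm is reflected in the relation $\re^{2\pi x}\mcL_u\re^{-2\pi x}=\mcL_u+2\pi\ri$. It provides two more inverses of $\mcL_u-\lambda$,
\begin{gather*}
R_\pm(\lambda):=\re^{\mp2\pi x}R(\lambda\mp2\pi\ri)\re^{\pm2\pi x},
\end{gather*}
which are holomorphic across the real axis. Let $G$ and $G_\pm$ be the convolution kernels of $R^0$ and~$R^0_\pm$. They are the Fourier integrals of $(a-\lambda)^{-1}$ along $\mbR$ and $\mbR\pm2\pi\ri$. By the residue theorem,
\begin{gather}\label{eq:residues}
G-G_+=\frac{\ri\re^{\ri\zeta x}}{1-z}\quad\text{if $0<\Im\zeta<2\pi$},\qquad G_--G_+=K:=\sum\frac{\ri\re^{\ri\zeta x}}{1-z},
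\end{gather}
where the sum runs over the two preimages. Putting $G_*:=1_{x>0}G_++1_{x<0}G_-$, we get
\begin{gather}\label{eq:kernels}
G_+=-1_{x<0}K+G_*,\qquad G_-=1_{x>0}K+G_*,\qquad \re^{2\pi|x|}G_*\in L^2.
\end{gather}

For $z\in\mbC\setminus\mbR_+$, taking $0<\Im\zeta<2\pi$, define
\begin{gather*}
\talpha(z):=\frac{d(\lambda)}{d(\lambda-2\pi\ri)}\quad\text{for $u\in L^2$},\qquad \alpha(z):=\exp\left(\frac{\ri\int u\,\rd x}{z-1}\right)\talpha(z)\quad\text{for $u\in X$}.
\end{gather*}
Then $\alpha(\bar z)=1/\overline{\alpha(z)}$. Moreover,
\begin{gather}\label{eq:large z}
\log\talpha(z)=-\frac{\ri\|u\|^2}{2z^2}+o\big(z^{-2}\big),\qquad z\to-\infty.
\end{gather}
Indeed, here $\lambda=-\ell+\pi\ri$ with $\ell/|z|\to1$, and on the segment from $\lambda-2\pi\ri$ to $\lambda$ we have
\begin{gather*}
\d_\lambda\log d=-\frac1{4\pi^2}\int|\widehat u(p)|^2\int\frac{\rd\xi}{(a(\xi+p)-\lambda)(a(\xi)-\lambda)^2}\,\rd p+O\big(\ell^{-5/2}\big).
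\end{gather*}
The inner integral is $O\big(\ell^{-2}\big)$ uniformly in $p$, and is asymptotic to $1/\big(2\ell^2\big)$ for fixed $p$.

\subsection{Jost solutions}\label{subsection:Jost}

Let $Z:=\{\zeta\ne0\colon 0\le\Im\zeta<\pi,\ |\Im a(\zeta)|<1\}$. We write $u^l:=1_{x<0}u$ and $u^r:=1_{x>0}u$.

\begin{lemma}\label{lemma:Jost}
Let $u\in X$ and $\zeta\in Z$.
\begin{enumerate}\itemsep=0pt
\item[$1.$] The equation $f=\re^{\ri\zeta x}+G_+*(uf)$ has a unique solution $f_\zeta=\re^{\ri\zeta x}m$ with bounded $m$. The function $um\in X$ and the values $m(x)$ depend continuously on $(u,\zeta)$, and holomorphically on $\zeta$ for $\Im\zeta>0$. If $\langle x\rangle^\gamma u\in X$, $0<\gamma<1$, then $um$ is locally $\gamma$-H\"older in real $\zeta$, uniformly along sequences that converge in this weighted norm.
\item[$2.$] For $\Im\zeta>0$ we have
\begin{gather}\label{eq:Jost-Pais}
\alpha(z)=1-\frac\ri{1-z}\int um\,\rd x.
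\end{gather}
Every negative eigenvalue of $\mcL_u$ is simple, with eigenfunction $f_{\zeta_+}$.
\item[$3.$] If $\Im\zeta>0$ and $\lambda\notin\spec\mcL_{u^r}$, then, with $C$ as in~\eqref{eq:resolvent bound},
\begin{gather}\label{eq:splitting}
\left|\frac{f_\zeta(x)}{\alpha(z;u^r)}-\re^{\ri\zeta x}\right|\le C\re^{2\pi|x|}\big(1+\dist(\lambda,\spec\mcL_{u^r})^{-1}\big)\big\|\re^{-|\cdot|\Im\zeta}u\big\|.
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
1. For $F=um$ the equation is $(1-\mcT)F=u$, where $\mcT F:=u\cdot\big(\big(\re^{-\ri\zeta x}G_+\big)*F\big)$. By~\eqref{eq:kernels}, this convolution maps bounded subsets of $X$ to bounded equicontinuous families. So the operators $\mcT$ on $X$ are strongly continuous in $(u,\zeta)$, and they are collectively compact when $(u,\zeta)$ varies in a compact set.

Suppose that $\psi=G_+*(u\psi)$ and that $\re^{-\ri\zeta x}\psi$ is bounded. Write $u=u_1+u_2$, where $u_1$ has compact support and $u_2$ is small in $X$. Then $\psi=\sum_k\big(R^0_+u_2\big)^kR^0_+(u_1\psi)$, and the series also converges in $\re^{-2\pi x}\mcD$. Hence $\re^{2\pi x}\psi$ lies in the kernel of $\mcL_u-\lambda+2\pi\ri$, which is zero by self-adjointness. Thus $1-\mcT$ is invertible. By collective compactness the inverse is strongly continuous, and it is bounded on compact sets of parameters.

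For compactly supported $u$ we have $f_\zeta=(1+R_+u)\re^{\ri\zeta x}$, and holomorphy follows by approximation. The H\"older bound follows from $F_\zeta-F_{\zeta'}=(1-\mcT_\zeta)^{-1}(\mcT_\zeta-\mcT_{\zeta'})F_{\zeta'}$, formula~\eqref{eq:kernels} and the inequality $\big|\re^{\ri\xi x}-1\big|\le2|\xi x|^\gamma$.

2. Let first $u$ be supported in a compact interval. On this interval $uR^0_+(\lambda)$ is similar to $uR^0(\lambda-2\pi\ri)$. By~\eqref{eq:residues}, $P:=uR^0-uR^0_+$ has rank one and trace $\ri(1-z)^{-1}\int u\,\rd x$. Hence
\begin{gather*}
d(\lambda)=d(\lambda-2\pi\ri)\,\re^{\tr P}\det\big(1-\big(1-uR_+^0\big)^{-1}P\big),
\end{gather*}
which is~\eqref{eq:Jost-Pais}. An eigenfunction satisfies $\psi=G*(u\psi)=c\re^{\ri\zeta_+x}+G_+*(u\psi)$, so $\psi=cf_{\zeta_+}$. Both statements extend to $u\in X$ by continuity. For the second one, note that an eigenspace has a basis made of limits of eigenfunctions of the approximating operators.

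3. Again we may assume that $u$ has compact support. Let $\phi:=\re^{\ri\zeta x}+(\mcL_{u^r}-\lambda)^{-1}\big(u^r\re^{\ri\zeta x}\big)$. By~\eqref{eq:residues} and~\eqref{eq:Jost-Pais}, $\phi=f_\zeta(\cdot;u^r)/\alpha(z;u^r)$. By the resolvent identity, $f_\zeta/\alpha(z;u^r)=\phi+R_+\big(u^l\phi\big)$. It remains to apply~\eqref{eq:resolvent bound} to both resolvents.
\end{proof}

The reflection $\psi(x)\mapsto\overline{\psi(-x)}$ commutes with $a(D)$, and reflecting $u$ does not change $\alpha$. So for $\bar\zeta\in Z$ we also have solutions $g_\zeta=\re^{\ri\zeta x}+G_-*(ug_\zeta)$. The difference $\alpha\big(z;u^l\big)g_\zeta-\re^{\ri\zeta x}$ satisfies the mirror image of the bound~\eqref{eq:splitting}.

Let $\lambda>0$ and $\sigma:=\operatorname{diag}(1,-1)$. Denote by $e_\pm$, $f_\pm$, $g_\pm$ the functions $\re^{\ri\zeta_\pm x}$, $f_{\zeta_\pm}$, $g_{\zeta_\pm}$ multiplied by $(\pm(1-z_\pm))^{-1/2}$, and form the rows $e=(e_+,e_-)$, $f$, $g$. Since $K(x-y)=\ri e(x)\sigma e(y)^*$, we have
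\begin{gather*}
f=gS,\qquad S:=1-\ri\sigma N,\qquad N:=\int e^*uf\,\rd x.
\end{gather*}
The matrix $\int f^*uf\,\rd x=N^*+\int f^*u\,G_+*(uf)\,\rd x$ is Hermitian, and $G_-(x)=\overline{G_+(-x)}$. This gives $N^*-N=\ri N^*\sigma N$, that is, $S^*\sigma S=\sigma$. By~\eqref{eq:Jost-Pais}, $S_{11}$ and $S_{22}$ are the boundary values of $\alpha$ at $z_+$ and $z_-$ from below. We define the reflection coefficient $r$ and the function $\nu\ge0$ by
\begin{gather*}
r:=\frac{S_{12}}{S_{22}}=\frac{\overline{S_{21}}}{\overline{S_{11}}},\qquad \nu:=-\frac1{2\pi}\log\big(1-|r|^2\big)=\frac1\pi\log|\alpha(z_\pm-\ri0)|.
\end{gather*}
For $s>0$ we write $\nu[s]$ for the value of $\nu$ at $\lambda=s-\log s-1$. Replacing $u$ by $u(x_0+\cdot)$ multiplies $r$ by $\re^{\ri px_0}$.

For $\lambda$ near $(0,\infty)$ let $\Psi:=(f_+/\alpha(z_+),g_-)$ if $\Im\lambda>0$, and $\Psi:=(g_+,f_-/\alpha(z_-))$ if $\Im\lambda<0$. This row is holomorphic in $\lambda$, and its continuous boundary values from above and below satisfy
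\begin{gather}\label{eq:jump}
\Psi^+=\Psi^-M(r),\qquad M(r):=\begin{pmatrix}1-|r|^2&-r\\ \bar r&1\end{pmatrix}.
\end{gather}
For a negative eigenvalue $\lambda_j$ we put $\kappa_j:=\kappa(\lambda_j)$ and $c_j:=2-2\kappa_j\cot\kappa_j>0$.

\begin{lemma}\label{lemma:time}
For a Schwartz solution of~\eqref{eq:ILW}, the quantities $\re^{-\ri t\Omega(p)}r$ and $\re^{\kappa_jc_jt}\|f_{\zeta_+(\lambda_j)}\|$ do not depend on $t$.
\end{lemma}

\begin{proof}
Let $V:=-2D\big(1-\re^{-D}\big)^{-1}u$ and $H:=(D-\lambda)^2+V$. Then $\Lambda V=\overline V=V+2Du$, and therefore
\begin{gather*}
(\mcL_u-\lambda)\circ H-(H+2Du)\circ(\mcL_u-\lambda)=D^2u+DV+2(1+u)Du=\ri u_t,
\end{gather*}
where $Du$, $D^2u$ and $DV$ act by multiplication. By its integral equation, $m$ is differentiable in $t$ and extends holomorphically to $0<\Im x<1$ with bounded derivatives. Also $m-1$ and its derivatives tend to zero at $+\infty$. Hence $\psi:=\big(\d_t+\ri H-\ri(1-z)^2\big)f_\zeta$ solves $\mcL_u\psi=\lambda\psi$, while $\re^{-\ri\zeta x}\psi$ is bounded and tends to zero at $+\infty$. The function $\re^{-\ri\zeta x}(\psi-G_+*(u\psi))$ has the same two properties, and its Fourier transform is supported in at most two points. So it vanishes, and $\psi=0$ by Lemma~\ref{lemma:Jost}.

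The same equation holds for $g_\zeta$, and the claim about $r$ follows from $f=gS$ and~\eqref{eq:identities}. For an eigenfunction we have $\int\Im V|f_{\zeta_+}|^2\rd x=\int u_x|f_{\zeta_+}|^2\rd x=0$, because $u_x=[\mcL_u,\d_x]$. Since $\Im(1-z_+)^2=\kappa_jc_j$, the second claim follows.
\end{proof}

\subsection{Trace formula}\label{subsection:trace}

We will twice use the following case of the Levinson--Sj\"oberg theorem, see \cite{Dom58}.
\begin{itemize}
\item[(L)] Subharmonic functions on a domain that are majorized by $C|\Im z|^{-2}$, with a fixed $C$, are uniformly bounded above on each compact subset.
\end{itemize}

\begin{lemma}\label{lemma:trace}
For $u\in L^2$ there is a positive measure $\mu_u$ of mass $\|u\|^2$ on $[\inf\spec\mcL_u,\infty)$ such that
\begin{gather}\label{eq:trace}
\log\talpha(z)=-\frac{\ri z}{2(z-1)}\int\frac{\rd\mu_u(\lambda)}{(z-z_+(\lambda))(z-z_-(\lambda))},\qquad z<0.
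\end{gather}
On $(-\infty,0)$ it equals $4\kappa(\lambda)\#\{j\colon\lambda_j<\lambda\}\rd\lambda$. If $u\in X$, then $\mu_u(\{0\})=0$ and $\rd\mu_u=2p\nu\,\rd\lambda=\Omega'\nu\,\rd p$ on $(0,\infty)$.
\end{lemma}

Note that a finite measure with support bounded below is determined by the right-hand side of~\eqref{eq:trace}. Stieltjes inversion along the curves $z_\pm(\lambda)$ recovers it away from $\lambda=0$, and what remains is the atom. Note also that the contribution of $\lambda_j$ to the mass is
\begin{gather*}
4\int_{\lambda_j}^0\kappa\,\rd\lambda=4\kappa_j(1-\kappa_j\cot\kappa_j)=2\kappa_jc_j.
\end{gather*}

\begin{proof}
Let first $u\in C_c^\infty$. Then~\eqref{eq:Jost-Pais} continues $\alpha$ meromorphically across the real $\zeta$-axis, including $\zeta=0$. So there are finitely many eigenvalues. Put $z_j:=z_+(\lambda_j)$ and $B(z):=\prod_j\frac{z-z_j}{z-\bar z_j}$. The function $h:=\log|\alpha/B|$ is harmonic for $\Im z<0$. Its boundary values are $0$ on the negative axis and $\pi\nu[s]\ge0$ on the positive one, with at most a positive logarithmic singularity at $z=1$.

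By Koebe's theorem, the distance from $\lambda$ to the two cuts is at least $|z-1||\Im z|/(4|z|)$. Hence~\eqref{eq:log d} gives $|h|\le C|z|^2/|\Im z|^2$ near $0$ and $\infty$. The function $\max(-h,0)$, extended by zero, is subharmonic in $\mbC\setminus\{0\}$. Applying (L) on rescaled annuli, we see that it is bounded, hence zero. Thus $h\ge0$. Since $h$ is bounded on the imaginary axis, its Herglotz measure has no atoms at $0$ and $\infty$, and $h$ is the Poisson integral of its boundary values.

By~\eqref{eq:large z}, $\log(\alpha/B)=O(1/z)$ as $z\to-\infty$. Monotone convergence then gives $\int_0^\infty\nu[s]\rd s<\infty$ and $\log(\alpha/B)=-\ri\int_0^\infty\frac{\nu[s]\rd s}{z-s}$. Since $\log\talpha=O\big(z^{-2}\big)$, we obtain
\begin{gather}\label{eq:trace in z}
\log\talpha=\sum_j\left(\log\frac{z-z_j}{z-\bar z_j}+\frac{z_j-\bar z_j}{z-1}\right)-\ri\int_0^\infty\left(\frac1{z-s}-\frac1{z-1}\right)\nu[s]\,\rd s.
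\end{gather}
Write the $j$-th summand as the integral of its $\lambda$-derivative from $0$ to $\lambda_j$, and pair the points $s=z_\pm(\lambda)$. Since $\rd z_\pm/\rd\lambda=z_\pm/(z_\pm-1)$, this gives~\eqref{eq:trace} with the stated densities. The mass is $\|u\|^2$ by~\eqref{eq:large z}.

For $u\in L^2$ we approximate $u$ and take a vague limit of the measures. The kernel in~\eqref{eq:trace} tends to zero as $\lambda\to+\infty$, so the formula persists, and~\eqref{eq:large z} again gives the mass. The densities pass to the limit by Hurwitz's theorem and, for $u\in X$, by Lemma~\ref{lemma:Jost}.

Finally, let $u\in X$. Then $R^0uR^0$ and $R-R^0$ are of trace class. Hence, for bounded $\lambda$,
\begin{gather*}
\d_\lambda\log d=-\tr\big(R-R^0-R^0uR^0\big)=O\big(|\Im\lambda|^{-2}\big),\qquad \log d=O\big(|\Im\lambda|^{-1}\big).
\end{gather*}
On the ray $z=1+\delta\re^{-\pi\ri/4}$ this gives $\log|\talpha|=O\big(\delta^{-2}\big)$ as $\delta\to0$. On the other hand, by~\eqref{eq:trace} and dominated convergence, $\delta^3\log|\talpha|$ tends to a non-zero multiple of $\mu_u(\{0\})$. So there is no atom.
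\end{proof}

\section{Modified scattering for the ILW equation}

The main result is stated and proved in Section~\ref{subsection:main}. To prepare for it, we compute the Jost solutions at points where the solution is small in Section~\ref{subsection:quiet}, and we recover the solution on intervals of length $\sqrt t$ in Section~\ref{subsection:windows}.

From now on $\langle x\rangle^{1/2+\eps}u_0\in L^2$, the function $u$ is the solution with datum $u_0$, and $r$, $\nu$, $d$, $\mu$, $\lambda_j$ refer to $u_0$. We fix $0<\gamma<\min(\eps,1)$, so that $r$ and $\nu$ are locally $\gamma$-H\"older. For $p>0$ put $\Sigma(p):=(0,z_+)\cup(z_-,\infty)$ and
\begin{gather}
\chi(p):=\nu\log\frac{2p^2(1-\re^{-p})^2\,\Omega''}{\Omega'}+\int_{\Sigma(p)}\frac{p\,(\nu[s]-\nu)}{(s-z_+)(s-z_-)}\,\rd s,\notag\\
\varphi(p):=\arg r-\arg\Gamma(\ri\nu)+\chi(p).\label{eq:phase}
\end{gather}
Define $u_\rad(t,x):=0$ for $x\ge0$, and
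\begin{gather}\label{eq:radiation}
u_\rad(t,x):=\sqrt{\frac{2\nu\Omega'}{t\Omega''}}\cos\left(px+t\Omega+\nu\log t+\varphi+\frac\pi4\right),\qquad x=-t\Omega'(p)<0.
\end{gather}
The value of $\varphi$ at the zeros of $r$ plays no role.

Fix any sequence $t_n\to+\infty$. Choose Schwartz solutions $u^n$ such that $u^n(0)\to u_0$ in the weighted norm and $\sup_{0\le t\le t_n}\|u^n(t)-u(t)\|\to0$. By Lemma~\ref{lemma:Jost}, the functions $r_n$, $\nu_n$ of $u^n(0)$ converge locally uniformly to $r$, $\nu$, with uniform H\"older bounds. We take the approximation so close that $(\nu_n-\nu)\log t_n\to0$ locally uniformly.

\subsection{Quiet points}\label{subsection:quiet}

For a sequence $x_n$ let $w_n:=u^n(t_n,x_n+\cdot)$ and $J_n:=\int_{-\infty}^0w_n\,\rd x$. We call the sequence \emph{quiet} if $w_n\to0$ in $L^2_{\rm loc}$, the numbers $J_n$ are bounded and $x_n/t_n\to-v$ for some $v\in\mbR$.

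After passing to a subsequence, we may assume that $J_n\to J$, that the determinants of $w_n^l$, $w_n^r$ converge locally uniformly to functions $d^l$, $d^r$, and that their measures converge vaguely to $\mu^l$, $\mu^r$. Formula~\eqref{eq:trace} and the description of the measure on $(-\infty,0)$ by the zeros of the determinant pass to these limits. Let $\alpha^l:=\lim\alpha\big(\cdot;w_n^l\big)$.

\begin{lemma}\label{lemma:quiet}
For a quiet sequence we have $d^ld^r=d$ and $\mu^l+\mu^r=\mu$. If $c_j>-v$, then $d^r(\lambda_j)=0$.
\end{lemma}

\begin{proof}
The squared Hilbert--Schmidt norm of $w_n^lR^01_{x>0}$ is $\iint_{x<0<y}w_n(x)^2|G(x-y)|^2\rd x\rd y$, which tends to zero. Hence $\big(1-w_n^lR^0\big)\big(1-w_n^rR^0\big)-\big(1-w_nR^0\big)\to0$ in the trace norm. Since the determinant is conserved, $d^ld^r=d$. Then $\mu^l+\mu^r=\mu$ by the uniqueness in~\eqref{eq:trace}.

Let $c_j>-v$, and let $\zeta_n$ be the value of $\zeta_+$ at the eigenvalue of $\mcL_{u^n(0)}$ that tends to $\lambda_j$. At $t=0$ the normalized eigenfunctions converge up to phase, and the Jost solutions converge locally. So the norms $\|f_{\zeta_n}(\cdot;u^n(0))\|$ are bounded. Lemma~\ref{lemma:time} then gives $\|f_{\zeta_n}(\cdot;w_n)\|\le\re^{-\kappa_j(v+c_j+o(1))t_n}\to0$. If $d^r(\lambda_j)\ne0$, the spectrum of $\mcL_{w_n^r}$ stays away from $\lambda_j$, and $\alpha\big(\re^{-\zeta_n};w_n^r\big)$ stays away from zero. This contradicts~\eqref{eq:splitting}.
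\end{proof}

We now recall the parabolic cylinder model \cite{DZ93,Its81}. For $|\rho|<1$ let
\begin{gather*}
\nu_0:=-\frac1{2\pi}\log\big(1-|\rho|^2\big),\qquad b=b(\rho):=\sqrt{\nu_0}\exp\ri\left(\arg\rho+\frac{3\pi}4-\arg\Gamma(\ri\nu_0)\right),\qquad c:=\re^{\pi\ri/4}.
\end{gather*}
The function $b$ is continuous, with $b(0)=0$. Let $\Phi^\pm(Y)$ be the entire matrix functions whose second columns are
\begin{gather*}
\re^{\pi\nu_0/4}\begin{pmatrix}-\ri cb\,{\rm D}_{\ri\nu_0-1}(-cY)\\ {\rm D}_{\ri\nu_0}(-cY)\end{pmatrix}\qquad\text{and}\qquad
\re^{-3\pi\nu_0/4}\begin{pmatrix}\ri cb\,{\rm D}_{\ri\nu_0-1}(cY)\\ {\rm D}_{\ri\nu_0}(cY)\end{pmatrix},
\end{gather*}
respectively, and with $\Phi^\pm_{11}(Y):=\overline{\Phi^\mp_{22}(\bar Y)}$, $\Phi^\pm_{21}(Y):=\overline{\Phi^\mp_{12}(\bar Y)}$. Put $\Phi:=\Phi^\pm$ for $\pm\Im Y>0$. The recurrences, the values at zero and the asymptotics of the parabolic cylinder functions \cite[Sections~16.5, 16.6]{WW27} give
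\begin{gather}\label{eq:model}
\Phi'=\begin{pmatrix}\ri Y/2&b\\ \bar b&-\ri Y/2\end{pmatrix}\Phi,\qquad \Phi^+=\Phi^-M(\rho),\qquad\det\Phi=1.
\end{gather}
They also show that $\Phi\re^{-\ri Y^2\sigma/4}$ is bounded and equals $(1+O(1/Y))(-Y)^{-\ri\nu_0\sigma}$ along non-real rays. These bounds are uniform for $\rho$ in compact subsets of the unit disc.

Consider a quiet sequence with $v=\Omega'(p_0)>0$, and let $\lambda_0$ correspond to $p_0$. Define $p_n$, $\vartheta_n$ and a real analytic coordinate $k=k_n(p)$, with $\rd k/\rd p>0$, by
\begin{gather*}
\Omega'(p_n)=-\frac{x_n}{t_n},\qquad px_n+t_n\Omega(p)=\vartheta_n+\frac{t_nk^2}2,\qquad k_n(p_n)=0.
\end{gather*}
Put $Y:=\sqrt{t_n}\,k$. By Lemma~\ref{lemma:time}, the reflection coefficient of $w_n$ is $\rho(k)\re^{\ri Y^2/2}$, where $\rho:=r_n\re^{\ri\vartheta_n}$. Let $\Phi$ be the model with the parameter $\rho_0:=\rho(0)$, so that $\nu_0=\nu_n(p_n)$. Finally, put
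\begin{gather*}
J_*(v):=-\int_{p_0}^\infty\nu\,\rd p=-\int_{\Sigma(p_0)}\nu[s]\,\rd s.
\end{gather*}

\begin{proposition}\label{proposition:local}
For real bounded $Y$, the Jost solution of $w_n$ satisfies $|g_-(x)|\le C\re^{2\pi|x|}$ and, for each fixed $x$,
\begin{gather*}
g_-(x)=\re^{\ri Y^2/4}\big(h_+\Phi^+_{12}(Y)e_+(x)+h_-\Phi^+_{22}(Y)e_-(x)\big)+o(1),\\
h_\pm:=\exp\ri\left(\frac{J_n-J_*(v)}{1-z_\pm(\lambda_0)}\pm\frac{\nu(p_n)}2\log t_n+\chi_\pm\right).
\end{gather*}
Here the real numbers $\chi_\pm$ depend only on $u_0$ and $p_0$, and $\chi_+-\chi_-=\chi(p_0)$.
\end{proposition}

\begin{proof}
It suffices to argue along a subsequence as above. Take any compact interval in $(0,\infty)$ with $\lambda_0$ in its interior. For large $n$ its image in the $k$-plane lies in a fixed thin rectangle $U$, symmetric about the real axis, on which the maps $k\mapsto\lambda$ are conformal and converge.

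\emph{Step 1. A matrix with the same jump.} Take $k_1$ slightly to the right of $U$, regard $\nu_n$ as a function of $k$ and put
\begin{gather*}
\eta(k):=\exp\left(\ri\int_0^{k_1}\big(\nu_n(k')-\nu_0\big)\left(\frac1{k'-k}-\frac1{k'}\right)\rd k'\right).
\end{gather*}
This function is uniformly $\gamma$-H\"older in each closed half of $U$, and $\eta(0)=1$. For $k>0$ we have $\eta^+/\eta^-=\big(1-|\rho|^2\big)/\big(1-|\rho_0|^2\big)$. Let ${\sf U}(\cdot)$ and ${\sf L}(\cdot)$ be the upper and lower unipotent matrices with a given off-diagonal entry, and let $\tau:=\rho/\big(1-|\rho|^2\big)$, $\tau_0:=\tau(0)$. Define
\begin{gather*}
T^+:={\sf L}(-\bar\rho_0)\eta^\sigma{\sf L}(\bar\rho),\qquad T^-:={\sf U}(-\rho_0)\eta^\sigma{\sf U}(\rho),\qquad k<0,\\
T^+:={\sf U}(\tau_0)(\eta^+)^\sigma{\sf U}(-\tau),\qquad T^-:={\sf L}(\bar\tau_0)(\eta^-)^\sigma{\sf L}(-\bar\tau),\qquad k>0.
\end{gather*}
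Since $M(\rho)={\sf U}(-\rho){\sf L}(\bar\rho)={\sf L}(\bar\tau)\big(1-|\rho|^2\big)^\sigma{\sf U}(-\tau)$, we have $M(\rho_0)T^+=T^-M(\rho)$.

In each of the four cases $T\eta^{-\sigma}$ is unipotent, and its off-diagonal entry is H\"older and vanishes at $k=0$. Extend this entry to the adjacent quadrant by mollifying at the scale $|\Im k|$ and multiplying by an angular cutoff that vanishes near the imaginary axis. The extension is H\"older, and its gradient is $O\big(|\Im k|^{\gamma-1}\big)$. This defines $T$ on $U\setminus\mbR$. Put
\begin{gather*}
P:=\Phi(Y)\,T(k)\,\re^{-\ri Y^2\sigma/4}.
\end{gather*}
Then $\det P=1$, and $P$ has the same jump~\eqref{eq:jump} as the row $\Psi$ of $w_n$. The matrix $T$ is upper triangular in the quadrants where $\re^{\ri Y^2/2}$ decays, and lower triangular in the other two. Therefore $P$ is uniformly bounded and
\begin{gather}
P=\big(t_n^{-\ri\nu_0/2}\delta(k)\big)^\sigma+o(1)\quad\text{for fixed non-real $k$},\qquad\delta:=\lim_{n\to\infty}(-k)^{-\ri\nu_0}\eta,\label{eq:outer P}\\
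\bar\d P=WP,\qquad|W|\le C|\Im k|^{\gamma-1}\re^{-t_n|\Re k\Im k|}.\notag
\end{gather}

For some $q>1$ the functions $k'\mapsto|\Im k'|^{\gamma-1}|k-k'|^{-1}$ are bounded in $L^q(U)$ uniformly in $k$. By H\"older's inequality, the area integral of $|W(k')|/|k-k'|$ over $U$ tends to zero uniformly in $k$. So a Neumann series gives a continuous solution of $\bar\d E=-EW$ with $E\to1$ uniformly on $U$. The row
\begin{gather*}
F(x,k):=\Psi(x)P^{-1}E^{-1}
\end{gather*}
is continuous in $k\in U$ and holomorphic off the axes. Hence it is holomorphic in $U$.

\emph{Step 2. The limit of $F$.} The integrals of $w_n^l$ and $w_n^r$ are bounded. Thus~\eqref{eq:log d}, the bound~\eqref{eq:splitting} and its mirror image give $\log\big(\re^{-2\pi|x|}|F|\big)\le C|\Im k|^{-2}$. By (L), $|F|\le C\re^{2\pi|x|}$ on compact subsets of $U$. This proves the bound for $g_-$.

The same estimates and Lemma~\ref{lemma:quiet} show that $\Psi\to\big(e_+/\alpha^l(z_+),e_-/\alpha^l(z_-)\big)$ for fixed non-real $k$. By~\eqref{eq:outer P} and Vitali's theorem, we have, locally uniformly in $U$,
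\begin{gather}\label{eq:limit of F}
F\,t_n^{-\ri\nu_0\sigma/2}\to(H_+e_+,H_-e_-),\qquad H_\pm:=\frac{\delta^{\mp1}}{\alpha^l(z_\pm)}.
\end{gather}
In particular, the functions $H_\pm$ extend holomorphically to $U$.

\emph{Step 3. Computation of $\alpha^l$.} Since $H_+(k)\overline{H_+(\bar k)}=1$, we have $|H_+|=1$ on the real axis. Hence $\log\big|\alpha^l(z_+-\ri0)\big|=-\log|\delta^+|$, which equals $0$ for $\lambda<\lambda_0$ and $\pi\nu$ for $\lambda>\lambda_0$. The interval was arbitrary, so Stieltjes inversion in~\eqref{eq:trace} shows that $\mu^l$ vanishes on $(0,\lambda_0)$ and equals $\mu$ on $(\lambda_0,\infty)$. There are no atoms, because $\mu^l\le\mu$. The zeros of $d$ are simple, and by Lemma~\ref{lemma:quiet} all of them are zeros of $d^r$. So $\mu^l$ also vanishes on $(-\infty,0)$. Rewriting~\eqref{eq:trace} in the form~\eqref{eq:trace in z}, we obtain
\begin{gather*}
\frac1{\alpha^l(z)}=\exp\ri\left(\frac{J-J_*(v)}{1-z}+\int_{\Sigma(p_0)}\frac{\nu[s]\,\rd s}{z-s}\right).
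\end{gather*}
Thus $H_\pm(0)t_n^{\pm\ri\nu_0/2}=h_\pm+o(1)$, where
\begin{gather*}
\chi_\pm:=\lim_{p\uparrow p_0}\left(\int_{\Sigma(p_0)}\frac{\nu[s]\,\rd s}{z_\pm(p)-s}\pm\nu(p_0)\log\Big(\sqrt{\Omega''(p_0)}\,(p_0-p)\Big)\right).
\end{gather*}
For bounded $Y$ we have $k\to0$ and $T\to1$. The formula for $g_-$ is then the second entry of $\Psi^+=FEP^+$.

To compute $\chi_+-\chi_-$, write $\nu[s]=(\nu[s]-\nu(p_0))+\nu(p_0)$. The first summand gives the integral in the definition of $\chi$. The second one gives the logarithm, because by~\eqref{eq:identities}
\begin{gather*}
\lim_{p\uparrow p_0}\left(\int_{\Sigma(p_0)}\frac{p\,\rd s}{(s-z_+(p))(s-z_-(p))}+2\log(p_0-p)\right)=\left.\log\frac{p^4}{z_-^2\beta^2}\right|_{p=p_0}.
\end{gather*}
The proposition is proved.
\end{proof}

\subsection{Intervals of length $\sqrt t$}\label{subsection:windows}

Fix a bounded open interval $I$ and a function $0\le\varrho\in C_c^\infty(I)$ with $\int\varrho\,\rd y=1$. For $v\in\mbR$ and $y\in I$ write $x=-vt_n+\sqrt{t_n}\,y$, and put
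\begin{gather*}
q_n(y):=\sqrt{t_n}\,u^n(t_n,x),\qquad J_n(y):=\int_{-\infty}^xu^n(t_n,x')\,\rd x',\\
\mcE_n(v):=\frac1{|I|}\int_Iq_n^2\,\rd y,\qquad \bar J_n(v):=\int_IJ_n\varrho\,\rd y.
\end{gather*}
Note that $\d_yJ_n=q_n$. So, if $v_n$ converges and $\mcE_n(v_n)$, $\bar J_n(v_n)$ are bounded, then $-v_nt_n+\sqrt{t_n}\,y_n$ is a quiet sequence whenever $y_n$ stays in a compact subset of $I$. For $v=\Omega'(p)>0$ let $\mcE(v):=\nu\Omega'/\Omega''$. By Lemma~\ref{lemma:trace}, $\mcE\,\rd v=\rd\mu$.

\begin{lemma}\label{lemma:window}
Let $v_n\to v>0$, and let $\mcE_n(v_n)$ and $\bar J_n(v_n)$ be bounded.
\begin{enumerate}\itemsep=0pt
\item[$1.$] We have $\liminf\mcE_n(v_n)\ge\mcE(v)$.
\item[$2.$] If $\mcE_n(v_n)\to\mcE(v)$ and $\bar J_n(v_n)\to J_*(v)$, then $q_n-\sqrt{t_n}\,u_\rad(t_n,x)\to0$ in $L^2(I,\rd y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may pass to subsequences. Let $\Omega'(p_n)=v_n$, and let $\psi$ be the Jost solution $g_-$ of $u^n(t_n)$ at $p=p_n$. By~\eqref{eq:kernels},
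\begin{gather*}
\psi=A_ne_++B_ne_-+G_**(u^n\psi),\qquad A_n:=\ri\int_{-\infty}^x\overline{e_+}u^n\psi\,\rd x',\qquad B_n:=1-\ri\int_{-\infty}^x\overline{e_-}u^n\psi\,\rd x'.
\end{gather*}
We apply Proposition~\ref{proposition:local} with the centre $x=-v_nt_n+\sqrt{t_n}\,y$. Its conclusions hold locally uniformly in $y\in I$. The bound for $g_-$ and~\eqref{eq:kernels} show that $G_**(u^n\psi)\to0$, and that $A_n$, $B_n$ change by $o(1)$ on bounded intervals of the $x$-axis. Since $e_+$ and $e_-$ are linearly independent, we get
\begin{gather}
A_n=h_+\re^{-\ri p_nx}\re^{\ri Y^2/4}\Phi^+_{12}(Y)+o(1),\qquad B_n=h_-\re^{\ri Y^2/4}\Phi^+_{22}(Y)+o(1),\label{eq:A and B}\\
\d_yA_n=\ri q_n\left(\frac{A_n}{1-z_+}+\frac{\re^{-\ri p_nx}B_n}\beta+o(1)\right).\label{eq:equation for A}
\end{gather}
Here $Y^2/2=p_nx+t_n\Omega(p_n)-\vartheta(x)$, where $\vartheta(x):=\min_{p>0}(px+t_n\Omega(p))$, and $Y\to y/\sqrt{\Omega''}$. The parameter of the model is $b=b(r)\re^{\ri\vartheta(x)}+o(1)$, with $r$ evaluated at $\lim p_n$. The quantity $\nu\log t_n$ varies by $O\big(t_n^{-\gamma/2}\log t_n\big)$ on $I$, so that, up to $o(1)$, the factors $h_\pm$ depend on $y$ only through $J_n(y)$.

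We may assume that $q_n\rightharpoonup q^{(0)}$ and $q_n\re^{-\ri p_nx}\rightharpoonup q^{(1)}$ in $L^2(I)$. We may also assume that the functions $h_\pm$ converge uniformly, and that $b\re^{-\ri p_nx}\to b_0\re^{-\ri Y^2/2}$ with a constant $b_0$. We keep the notation $h_\pm$ for the limits, so that $\d_yh_+=\ri q^{(0)}h_+/(1-z_+)$. By~\eqref{eq:A and B}, $A_n$ and $B_n$ converge locally uniformly to functions $A$ and $B$. Differentiating the limit with the help of~\eqref{eq:model}, and passing to the limit in~\eqref{eq:equation for A}, we obtain two expressions:
\begin{gather*}
\d_yA-\frac{\ri q^{(0)}A}{1-z_+}=\frac{h_+b_0\re^{-\ri Y^2/2}}{h_-\sqrt{\Omega''}}\,B=\frac{\ri q^{(1)}}\beta\,B.
\end{gather*}
The zeros of $B$ are isolated. Therefore
\begin{gather*}
q^{(1)}=-\frac{\ri\beta}{\sqrt{\Omega''}}\frac{h_+}{h_-}\,b_0\re^{-\ri Y^2/2},\qquad 2\big|q^{(1)}\big|^2=\mcE(v).
\end{gather*}
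By the Riemann--Lebesgue lemma,
\begin{gather*}
\mcE_n(v_n)=\mcE(v)+\frac1{|I|}\int_I\big(q_n-2\Re\big(q^{(1)}\re^{\ri p_nx}\big)\big)^2\rd y+o(1).
\end{gather*}
This proves part 1. In the situation of part 2 the integral tends to zero. Hence $q^{(0)}=0$, and so $J_n(y)\to J_*(v)$ uniformly. Then $h_+/h_-=\exp\ri(\nu(p_n)\log t_n+\chi)+o(1)$. Inserting the value of $b$, we see that $2\Re\big(q^{(1)}\re^{\ri p_nx}\big)=\sqrt{t_n}\,u_\rad(t_n,x)+o(1)$.
\end{proof}

\subsection{Modified scattering}\label{subsection:main}

We can now prove our main result.

\begin{theorem}\label{main theorem}
Let $u_0$ be real, with $\langle x\rangle^{1/2+\eps}u_0\in L^2(\mbR)$ for some $\eps>0$, and let $u$ be the solution of the ILW equation~\eqref{eq:ILW} with this datum.
\begin{enumerate}\itemsep=0pt
\item[$1.$] With $u_\rad$ given by~\eqref{eq:phase} and~\eqref{eq:radiation}, we have
\begin{gather*}
\lim_{t\to+\infty}\|u(t)-u_\rad(t)\|_{L^2(-\infty,0)}=0.
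\end{gather*}
\item[$2.$] Let $u_+\in L^2$ be the real function with $\widehat u_+(p)=\sqrt{\pi\nu\Omega'}\,\re^{\ri\varphi}$ for $p>0$. Then $u_\rad(t)$ differs by $o(1)$ in $L^2(\mbR)$ from
\begin{gather*}
u_{\rm mod}(t):=\exp\left(\ri t\Omega(D)+\ri\sgn(D)\frac{|\widehat u_+(D)|^2}{\pi\Omega'(D)}\log t\right)u_+.
\end{gather*}
\item[$3.$] We have
\begin{gather*}
\lim_{t\to+\infty}\|u(t)-u_{\rm mod}(t)\|^2_{L^2(\mbR)}=\sum_j4\kappa_j(1-\kappa_j\cot\kappa_j),
\end{gather*}
where the sum runs over the negative eigenvalues of $\mcL_{u_0}$. Thus $u(t)-u_{\rm mod}(t)\to0$ in $L^2(\mbR)$ if and only if $\mcL_{u_0}\ge0$. This is the case, for example, whenever $u_0\le0$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Since the sequence $t_n$ is arbitrary, it is enough to show that $u^n(t_n)-u_\rad(t_n)\to0$ in $L^2(-\infty,0)$ along a subsequence.

Integrate~\eqref{eq:ILW} in $x$ and $t$ and average with $\varrho$. The multiplier $\Omega(p)/p$ is $O\big(p^2\big)$, and the second derivative of $t_n^{-1/2}\varrho\big(t_n^{-1/2}x\big)$ has norm $O\big(t_n^{-5/4}\big)$. So the dispersive term contributes $O\big(t_n^{-1/4}\big)$, and, with $x=-vt_n+\sqrt{t_n}\,y$,
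\begin{gather}\label{eq:flux}
\bar J_n(v)=\int_I\int_{-\infty}^xu^n(0,x')\,\rd x'\varrho\,\rd y-\int_0^1\int_It_nu^n(\theta t_n,x)^2\varrho\,\rd y\,\rd\theta+O\big(t_n^{-1/4}\big).
\end{gather}
The first term is bounded, and it tends to zero for $v>0$. The second term and $\mcE_n$ are bounded in $L^1(\mbR,\rd v)$. By Chebyshev's inequality, $\mcE_n$ and $\bar J_n$ are uniformly bounded outside sets of arbitrarily small measure.

We claim that
\begin{gather}\label{eq:density}
\mcE_n\to\mcE\qquad\text{in $L^1(0,\infty)$}.
\end{gather}
By the preceding remark and part 1 of Lemma~\ref{lemma:window}, $\max(\mcE-\mcE_n,0)$ tends to zero locally in measure, hence in $L^1(0,\infty)$. On the other hand, for any $\delta>0$ every subsequence has a further subsequence that admits quiet points with $\lim x_n/t_n\in[\delta/2,\delta]$. By Lemmas~\ref{lemma:trace} and~\ref{lemma:quiet},
\begin{gather*}
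\liminf\|w_n^r\|^2\ge\mu^r(\mbR)\ge\sum_{c_j>\delta}2\kappa_jc_j.
\end{gather*}
Since $\int_0^\infty\mcE_n\,\rd v\le\big\|w_n^l\big\|^2$ for large $n$, letting $\delta\to0$ gives
\begin{gather*}
\limsup\int_0^\infty\mcE_n\,\rd v\le\|u_0\|^2-\sum_j2\kappa_jc_j=\int_0^\infty\mcE\,\rd v.
\end{gather*}
This proves~\eqref{eq:density}.

Formula~\eqref{eq:density} holds for every interval $I$, and also with the times $\theta t_n$, $0<\theta\le1$, in place of~$t_n$. Approximating $\varrho$ uniformly by step functions, we see that the inner integral in the second term of~\eqref{eq:flux} tends to $\theta^{-1}\mcE(v/\theta)$ in $L^1((0,\infty),\rd v)$. Its norm is at most $\|u^n(0)\|^2$, so we can integrate in $\theta$. Along a subsequence, for almost every $v>0$, we therefore have $\mcE_n(v)\to\mcE(v)$ and
\begin{gather*}
\bar J_n(v)\to-\int_0^1\mcE\left(\frac v\theta\right)\frac{\rd\theta}\theta=-\int_v^\infty\frac{\mcE(v')}{v'}\,\rd v'=J_*(v).
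\end{gather*}

Take $I=(0,1)$. By part 2 of Lemma~\ref{lemma:window}, the functions
\begin{gather*}
\Delta_n(v):=\int_0^1\big(q_n-\sqrt{t_n}\,u_\rad(t_n,x)\big)^2\rd y
\end{gather*}
tend to zero almost everywhere on $(0,\infty)$. With $\mcE$ extended by zero, they are majorized by $2\mcE_n(v)+4\int_0^1\mcE\big(v-y/\sqrt{t_n}\big)\rd y$, which converges in $L^1(0,\infty)$. Hence
\begin{gather*}
\|u^n(t_n)-u_\rad(t_n)\|^2_{L^2(-\infty,0)}\le\int_0^\infty\Delta_n\,\rd v\to0.
\end{gather*}

2. Lemma~\ref{lemma:trace} gives $\|u_+\|^2=\mu((0,\infty))$. Put $F_t(p):=\widehat u_+(p)\re^{\ri\nu(p)\log t}$. Then
\begin{gather*}
u_{\rm mod}=2\Re\frac1{2\pi}\int_0^\infty F_t(p)\re^{\ri(px+t\Omega)}\rd p,\qquad u_\rad=2\Re\left.\frac{F_t(p)\re^{\ri(px+t\Omega+\pi/4)}}{\sqrt{2\pi t\Omega''}}\right|_{x=-t\Omega'(p)}.
\end{gather*}
Both expressions are bounded in $L^2$ by $C\|F_t\|$, uniformly in $t$. So we may replace the factor $\widehat u_+$ by a function in $C_c^\infty(0,\infty)$. We may then mollify $\nu$ in the exponent at the scale $t^{-1/10}$, with an error $O\big(t^{-\gamma/10}\log t\big)$. After this $\d_p^jF_t=O\big(t^{j/9}\big)$, and the claim is the stationary phase formula.

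3. By parts 1 and 2, $\|u(t)\|^2_{L^2(-\infty,0)}\to\|u_+\|^2$ and $\|u(t)-u_{\rm mod}(t)\|^2=\|u(t)\|^2_{L^2(0,\infty)}+o(1)$. Since $\|u(t)\|=\|u_0\|$, the limit equals $\|u_0\|^2-\mu((0,\infty))$, which is $\sum_j2\kappa_jc_j$ by Lemma~\ref{lemma:trace}. All the terms of this sum are positive, and the theorem is proved.
\end{proof}

\end{document}
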